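\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}
\def\c{\mathbb{C}}
\def\K{\mathbb{K}}
\def\F{\mathbb{F}}
\def\D{\mathcal{D}}
\def\O{\mathcal{O}}
\def\B{\mathcal{B}}
\def\CS{\mathcal{S}}
\def\r{\mathfrak{r}}
\def\d{\partial}
\def\a{\mathbf{a}}
\def\X{\mathsf{X}}
\def\Y{\mathsf{Y}}
\def\cz{\c\langle z\rangle}
\begin{document}
\title{The growth of subalgebras of the Weyl skew field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Q$ be the quotient skew field of the first Weyl algebra, or of the ring of differential operators on any complex affine curve. We prove that a finitely generated subalgebra of $Q$ is commutative, or has quadratic growth, or has cubic growth, or contains a free algebra on two generators. The same holds for the skew field of the quantum plane. Thus these skew fields satisfy a Tits alternative for subalgebras, and the Gelfand--Kirillov dimensions of their subalgebras are exactly $0,1,2,3$ and $\infty$.
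\end{abstract}
\maketitle

\section{Introduction and statement of results}

Our starting point is a theorem of Makar-Limanov about the quotient skew field of the Weyl algebra $\c[x,\d]$. Here and below, a \emph{free algebra} means a free associative $\c$-algebra on two generators.

\begin{theorem}[\cite{M}]
The quotient skew field of the Weyl algebra contains a free algebra.
\end{theorem}

At the opposite extreme lie the subalgebras studied by Berest and Wilson in \cite{BW}: those which generate the skew field and have more than one maximal abelian ad-nilpotent (mad) subalgebra. Such an algebra embeds in $\c(x)[\d]$, so its finitely generated subalgebras are no larger, in the sense of growth, than the Weyl algebra. In this paper we drop all hypotheses on the subalgebra and determine what lies between the two extremes.

Let $R$ be an algebra generated by a finite-dimensional subspace $V$ containing $1$. Its \emph{growth function} is $\gamma(n):=\dim V^n$. We say that $R$ has \emph{quadratic} (respectively \emph{cubic}) growth if $\gamma(n)/n^2$ (respectively $\gamma(n)/n^3$) stays between two positive constants. This does not depend on $V$.

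\begin{theorem}\label{T1}
Let $X$ be an irreducible complex affine curve, let $Q$ be the quotient skew field of its ring of differential operators $\D(X)$, and let $R$ be a finitely generated subalgebra of $Q$. Then exactly one of the following holds:
\begin{enumerate}
\item $R$ is commutative;
\item $R$ has quadratic growth;
\item $R$ has cubic growth;
\item $R$ contains a free algebra.
\end{enumerate}
\end{theorem}

In case (1) the growth is at most linear, because subfields of $Q$ have transcendence degree at most $1$ (see \cite{B}, Theorem 1.4). Case (3) does occur, by a well-known example (cf.\ \cite{KL}, Chapter 4). Let $h=x\d$, and let $V$ be spanned by $1,x^{\pm1},h^{\pm1}$. By partial fractions, $V^n$ lies in the span of the elements $x^i(h+j)^k$ with $|i|,|j|,|k|\le n$, where $j=0$ if $k\ge0$. It contains those with $|i|,|j|,|k|\le n/5$, so the growth is cubic.

\begin{corollary}
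Every subalgebra of $Q$ has Gelfand--Kirillov dimension $0$, $1$, $2$, $3$ or $\infty$. No finitely generated subalgebra has intermediate growth, and every one of exponential growth contains a free algebra.
\end{corollary}

Our arguments use only a few properties of differential operators, and these hold for $q$-difference operators too.

\begin{theorem}\label{T2}
Theorem~\ref{T1} also holds for the quotient skew field of the quantum plane $\c\langle x,y\rangle/(yx-qxy)$, where $q\in\c^*$ is not a root of unity.
\end{theorem}

Theorem~\ref{T1} bears on two older lines of work. The first is the classification of domains of low growth. Artin and Stafford \cite{AS} described the graded domains of Gelfand--Kirillov dimension $2$, and Smoktunowicz \cite{Sm} proved their conjecture that no graded domain has dimension strictly between $2$ and $3$. The same gap is conjectured for ungraded domains (see \cite{BR2}). Bell and Smoktunowicz \cite{BS} showed that the domains of dimension less than $3$ with a nonzero locally nilpotent derivation are commutative or are algebras of differential operators on curves. Our theorems give the gap, with no grading and no derivation, for all domains inside the skew fields above. The second line is the search for free subalgebras (see \cite{M}, \cite{BR1}, \cite{BR2}). The results there concern a whole skew field, where one is free to take inverses; here the free algebra has to be found inside the given ring $R$. The statement resembles the Tits alternative for linear groups \cite{T}. It fails for domains in general, which can have intermediate growth \cite{S}.

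The proof goes as follows. The denominators of the elements of $R$ are governed by an algebra $H$ of finite matrices over a ring of noncommutative power series (Sections~\ref{poles} and \ref{rep}). The growth is quadratic if $H$ is finite-dimensional, and at least cubic otherwise (Section~\ref{gap}). If $R$ contains no free algebra, then $H$ is triangular with diagonal blocks of linear growth (Sections~\ref{graded} and \ref{nofree}). A count modelled on the Hodge index theorem then shows that $H$ itself has linear growth (Sections~\ref{index} and \ref{proof}). Section~\ref{nofree} adapts two ideas from the theory of products of complex matrices, namely extremal norms \cite{Ba} and quasi-multiplicativity \cite{F}. The facts needed about differential operators are proved in Section~\ref{app}.

We do not treat the two remaining families in Artin's conjectural list of noncommutative function fields \cite{Ar}, which are built from elliptic curves.

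\section{Poles and zeros}\label{poles}

In this section we explain how to measure denominators in $Q$. The main point is Lemma~\ref{genpos}, on which our lower bounds depend.

We assume from now on that $R$ is \emph{not commutative}. Let $\K$ be the function field of $X$ and $\d$ a nonzero derivation of $\K$. Fix a basis $v_1,\dots,v_m$ of $V$, and write
$$
v_i=u^{-1}b_i,\qquad u,b_i\in\K[\d],
$$
with $u$ monic of positive order. Choose a smooth affine curve $U$ with function field $\K$, so small that $\d$ is a nowhere vanishing regular vector field on $U$ and the coefficients of $u$ and the $b_i$ are regular. Set $A:=\D(U)=\O(U)[\d]$. This is a hereditary Noetherian domain with quotient skew field $Q$, and its finitely generated torsion modules have finite length (see \cite{MR}). The letter $C$ will denote positive constants, independent of $n$ and $k$, which may change from line to line.

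Modules are right modules unless we say otherwise, and $|N|$ is the length of $N$. The functor
$$
N\mapsto N^\vee:=\Hom_A(N,Q/A)\simeq\Ext^1_A(N,A)
$$
is an exact duality between right and left modules of finite length. A \emph{lattice} is a finitely generated submodule of $Q$ containing $A$. If $L$ is a lattice, then $(L/A)^\vee\simeq A/\{p\in A:pL\subseteq A\}$; similarly for left lattices.

The \emph{pole module} of $q\in Q$ is $P(q):=(qA+A)/A$. Its dual is the left pole module $(Aq+A)/A$. We write $\ell(q)$ for its length and $\delta(q)$ for its Loewy length, and set $Q_j:=\{q:\delta(q)\le j\}$. Thus $Q_j$ is an $A$-bimodule, and $Q_j/A$ is the $j$th socle of $Q/A$ on either side. The chain $A\subseteq A+q_1A\subseteq A+q_1A+q_1q_2A$ shows that
\begin{equation}\label{prod}
\text{$P(q_1q_2)$ lies in an extension of a quotient of $P(q_2)$ by $P(q_1)$.}
\end{equation}
In particular $\ell$ and $\delta$ are subadditive on products.

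Let $S$ be the finite set of composition factors of $A/uA$, and $\CS$ the category of finite length modules with composition factors in $S$. The elements $q$ with $P(q)\in\CS$ form an algebra $\B$ containing $A$, $u^{-1}$ and $R$. The next proposition, proved in Section~\ref{app}, contains everything else that we need to know about $A$.

\begin{proposition}\label{facts}
\textup{(a)} For $F,F'\in S$ we have $\End_AF=\c$ and $\dim\Ext^1_A(F,F')<\infty$.

\textup{(b)} There is an additive function $\rk$ on modules of finite length, with values in $\mathbb{Z}_{\ge0}$, invariant under duality and positive on $S$, such that $\rk P(r^{-1})\le\rk P(r)+Cn$ for all nonzero $r\in V^n$.

\textup{(c)} $\dim(V^n\cap A)=O(n^2)$.

\textup{(d)} If $V_1\subset\B$ is a finite-dimensional space containing $1$, then the socles of $V_1^nA/A$ and $AV_1^n/A$ have length $O(n)$.

\textup{(e)} There are $a,b\in R$ such that the products $a^ib^j$ are linearly independent.
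\end{proposition}

For $r\ne0$ we put $\zeta(r):=\rk P(r^{-1})$, and think of it as the number of zeros of $r$. By (b),
\begin{equation}\label{zeros}
\zeta(r)\le C(\ell(r)+n)\qquad(0\ne r\in V^n).
\end{equation}

\begin{lemma}\label{easy}
\textup{(i)} If $L$ is a lattice, $L'$ a left lattice and $q\in LL'$, then $\ell(q)\le|L/A|+|L'/A|$.

\textup{(ii)} Let $J\subset\B$ be a finitely generated submodule, and suppose $rJ\subseteq Q_j$ with $r\neq0$. Then $(J+A)/A$ has a submodule of length at most $\zeta(r)$ with quotient of Loewy length at most $j$. In particular, $\delta(q)\le\delta(rq)+\zeta(r)$ for $q\in\B$.

\textup{(iii)} Let $\a$ be a square matrix over $R$, and $V_1\subset\B$ a finite-dimensional space. The products $xey$, where $x,y\in V_1$ and $e$ is an entry of some $\a^j$ with $j<n$, generate a submodule of $Q/A$ of length $O(n)$, on either side.
\end{lemma}
\begin{proof}
(i) The right ideal $\{p\in A:L'p\subseteq A\}$ has colength $|L'/A|$, and $q$ maps it into $L$.

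(ii) Take the intersection with $P(r^{-1})$. It belongs to $\CS$, so its length is at most its rank. The quotient is a quotient of $(J+r^{-1}A)/r^{-1}A\simeq(rJ+A)/A$.

(iii) Let $L$ be the module of columns with entries in $A+V_1A$. The successive quotients of the sums $\sum_{j<n}\a^jL$ are quotients of $(L+\a L)/L$. Now take coordinates and multiply on the left by a basis of $V_1$.
\end{proof}

With $a,b$ as in Proposition~\ref{facts}(e), let $W_n$ be the span of the $a^ib^j$ with $i,j<n$. It has dimension $n^2$, but by Lemma~\ref{easy} and \eqref{zeros} its elements have only $O(n)$ poles and zeros. We fix positive integers $c_0,c_1$ such that, with $\kappa=\kappa(n):=c_0n$,
\begin{equation}\label{kappa}
W_n\subseteq V^{c_1n},\qquad V^{c_1n}u^{-1}\subseteq Q_\kappa,\qquad \ell(x),\,\zeta(x)\le\kappa\quad(0\ne x\in W_n).
\end{equation}

The modules in $\CS$ are infinite-dimensional, so we replace them by multiplicity spaces. The left module $\B/A$ is injective in the category of unions of left modules dual to those of $\CS$, and it contains each $F^\vee$, $F\in S$. Hence it has a direct summand $I$ which is an injective hull, in that category, of $\bigoplus_{F\in S}F^\vee$. For $N\in\CS$ set
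$$
\omega N:=\Hom_A(N^\vee,I)\ \subseteq\ \Hom_A(N^\vee,\B/A)=N .
$$
Thus $\omega N$ is a subspace of $N$ of dimension $|N|$, and there is a linear projection $\varepsilon:N\to\omega N$ commuting with all module homomorphisms. Let $\Pi:=\End_AI$, and let $\r$ be its radical. By Gabriel's description of locally finite categories (\cite{G}, Chapter IV) and Proposition~\ref{facts}(a), the algebras $\Pi/\r^j$ are finite-dimensional, $\Pi$ is their inverse limit, and $\omega$ is an equivalence from $\CS$ to the finite-dimensional left $\Pi$-modules killed by a power of $\r$. In particular $\Pi$ is topologically finitely generated. We extend $\omega$ to unions, and say that $h\in\Pi$ \emph{kills} $N$ if $h\,\omega N=0$.

\begin{lemma}\label{genpos}
Let $J\subset\B$ be a lattice, and suppose $l\,|J/A|\le n^2$. Then there are $x_1,\dots,x_l\in W_n$ such that, for $q_1,\dots,q_l\in J$,
$$
\textstyle\sum_\alpha x_\alpha q_\alpha\in Q_\kappa\quad\Longrightarrow\quad q_1,\dots,q_l\in Q_{2\kappa}.
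$$
The same holds for left lattices, with the products reversed.
\end{lemma}
\begin{proof}
Each $x=(x_\alpha)\in W_n^l$ defines a homomorphism $(J/A)^l\to Q/Q_\kappa$. Suppose $\xi\in\omega(J/A)^l$ has a component outside $Q_{2\kappa}/A$. By Lemma~\ref{easy}(ii), no nonzero element of $W_n$ maps that component to zero. So the $x$ that annihilate $\xi$ form a subspace of codimension at least $n^2$. Up to scalars, such $\xi$ form a variety of dimension less than $l|J/A|\le n^2$, so a general $x$ annihilates none of them. For this $x$ the kernel $K$ satisfies $\omega K\subseteq(Q_{2\kappa}/A)^l$, hence $K\subseteq(Q_{2\kappa}/A)^l$. The left-handed proof is the same.
\end{proof}

\section{Matrices of power series}\label{rep}

We now attach to the generators $v_i$ a representation $\mu$ of $\Pi$, and bound the growth of $R$ in terms of it.

Let $T:=\c\langle\langle z_1,\dots,z_m\rangle\rangle$. The \emph{order} of a series, or of a matrix of series, is the least degree occurring in it. For a word $w$ in the $z_i$ we write $w(v)$ for the corresponding product of the $v_i$. A \emph{point} of size $N$ is an $m$-tuple $Z$ of $N\times N$ matrices. We call a complex point \emph{$n$-nilpotent} if $w(Z)=0$ for all words of length $n$. For a nilpotent point, set
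$$
G(Z):=\Bigl(u-\sum b_iZ_i\Bigr)^{-1}=\sum_ww(v)u^{-1}\,w(Z),\qquad \Psi(Z):=G(Z)A^N/A^N .
$$
Then $\Psi(Z)$ is a submodule of $(\B/A)^N$. Putting $Z$ in triangular form, we see that it has length $Nd$, where $d:=|A/uA|$. As $Z$ runs over the $n$-nilpotent points, the coordinates of the modules $\Psi(Z)$ generate $L_n/A$, where
$$
L_n:=V^{n-1}u^{-1}A\ \supseteq\ V^{n-1}A .
$$

Choose $a_1,\dots,a_d\in A$ so that the classes $[u^{-1}a_j]$ form a basis of $\omega(u^{-1}A/A)$. Extend the dual basis to linear functionals $\lambda_i$ on $\omega(\B/A)$. For $h\in\Pi$, define functionals on $\B$ and a matrix $\theta(h)\in M_d(T)$ by
\begin{equation}\label{theta}
\varphi^h_{ij}(q):=\lambda_i\bigl(h\,\varepsilon[qu^{-1}a_j]\bigr),\qquad \theta(h)_{ij}:=\sum_w\varphi^h_{ij}(w(v))\,w .
\end{equation}
The constant term of $\theta(1)$ is the identity, so we may set $\mu(h):=\theta(h)\theta(1)^{-1}$.

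\begin{proposition}\label{mu}
The map $\mu:\Pi\to M_d(T)$ is a continuous algebra homomorphism. For each nilpotent point $Z$, the functionals $\lambda_i$, applied to each coordinate, identify $\omega\Psi(Z)$ with $\c^d\otimes\c^N$, and $h$ then acts as $\mu(h)(Z)$. Further, $\ord\mu(h)\ge n$ if and only if $h$ kills $L_n/A$.
\end{proposition}
\begin{proof}
Let $\lambda:\omega\Psi(Z)\to\c^d\otimes\c^N$ be the map in question, and define $\iota$ in the other direction by $\iota(e_j\otimes\xi):=\varepsilon[G(Z)\xi a_j]$. Then $\lambda h\iota=\theta(h)(Z)$. Since $\theta(1)(Z)$ is invertible and both spaces have dimension $Nd$, the maps $\lambda$ and $\iota$ are bijective, and $\lambda h\lambda^{-1}=\mu(h)(Z)$. A series has order at least $n$ if and only if it vanishes at all $n$-nilpotent points. The remaining assertions follow.
\end{proof}

Let $H:=\mu(\Pi)$, and let $p(n)$ be the dimension of $H$ modulo the matrices of order at least $n$.

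\begin{proposition}\label{upper}
$\gamma(n)\le Cn^2\,p(n+1)$.
\end{proposition}
\begin{proof}
The module $\omega(V^nA/A)$ has a socle of dimension $O(n)$, and $\Pi$ acts on it through an algebra of dimension at most $p(n+1)$. It therefore embeds in a sum of $O(n)$ copies of the dual of that algebra, so $|V^nA/A|\le Cn\,p(n+1)$. Let $I_n:=\{x\in A:V^nx\subseteq A\}$. The module $A/I_n$ is dual to $AV^n/A$, so its largest semisimple quotient has length $O(n)$. Hence $\Hom_A(A/I_n,V^nA/A)$ has dimension at most $Cn^2p(n+1)$. Left multiplication embeds $V^n/(V^n\cap A)$ in this space, and we conclude by Proposition~\ref{facts}(c).
\end{proof}

Let $P'$ be an $H$-stable direct summand of the right $T$-module $T^d$. It is free, because $T$ is local; let $\mu'$ be the representation of $\Pi$ on it. Evaluating a basis of $P'$ at $Z$ gives a $\Pi$-submodule $P'(Z)\subseteq\c^d\otimes\c^N$ on which $h$ acts as $\mu'(h)(Z)$. This corresponds to a submodule $\Psi'(Z)\subseteq\Psi(Z)$. We write $M_n\subseteq L_n$ for the lattice such that $M_n/A$ is generated by the coordinates of the $\Psi'(Z)$, for all $n$-nilpotent $Z$.

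\begin{lemma}\label{Mn}
$V^kM_n\subseteq M_{n+k}+L_k$.
\end{lemma}
\begin{proof}
It is enough to treat $k=1$. Let $Z$ be $n$-nilpotent, let the column $q\in G(Z)A^N$ represent an element of $\Psi'(Z)$, and let $\xi$ be a complex row vector. Fix $i$, and define an $(n+1)$-nilpotent point by
$$
Z^+_j:=\begin{pmatrix}0&\delta_{ij}\xi\\0&Z_j\end{pmatrix}.
$$
Projection to the last $N$ coordinates maps $P'(Z^+)$ onto $P'(Z)$, hence $\Psi'(Z^+)$ onto $\Psi'(Z)$. So some column $(q_0,q)$ represents an element of $\Psi'(Z^+)$. Then $q_0\in M_{n+1}$ and $uq_0-b_i\xi q\in A$. Thus $v_i\xi q\in M_{n+1}+u^{-1}A$, as required.
\end{proof}

\section{The gap between quadratic and cubic growth}\label{gap}

Here we show that if $\mu(\r)$ is not nilpotent, then $R$ has at least cubic growth.

Order the free group on the $z_i$ so that the total degree is nondecreasing, and let $\F$ be its Malcev--Neumann skew field (see \cite{C}). Then $T\subset\F$, and $\ord$ extends to a valuation of $\F$. By a \emph{factor} we mean a composition factor of the $H$-$\F$-bimodule $\F^d$. We call a factor \emph{active} if $\r$ does not annihilate it. If $\r$ does not act nilpotently on $P'$, then $P'\otimes_T\F$ has an active factor.

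\begin{lemma}\label{g}
There is a $g\in\r$ with $\ord\mu(g)\ge1$ which is invertible on every active factor.
\end{lemma}
\begin{proof}
Linear independence over $\F$ of vectors depending linearly on $t\in\c$, if it holds for one $t$, holds for all but finitely many. So we can choose $g\in\r$ having the largest possible rank on all factors at once. On an active factor $E$ we then have $\r\ker g\subseteq gE$. Indeed, if $ge=0$ and $xe\notin gE$, then $g+tx$ has larger rank than $g$ for almost all $t$.

If $g$ is not invertible on $E$, the span of $\r\ker g$ is therefore a proper sub-bimodule, hence zero. The vectors annihilated by $\r$ then form a nonzero sub-bimodule, which is impossible as $E$ is active. Finally, replace $g$ by a power.
\end{proof}

We fix this $g$ for the rest of the paper.

\begin{lemma}\label{rank}
Let $\mathbf{g}\in M_e(T)$ have positive order. There are an integer $r\geq0$ and a complex point $Z_0$, of some size $N$, with the following properties.

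\textup{(i)} The matrix $\mathbf{g}(sZ_0)$ over $\c[[s]]$ has exactly $rN$ nonzero eigenvalues, counted with multiplicity.

\textup{(ii)} If $Z$ is a point of size $N'$ whose entries are commutative power series without constant term, then $\mathbf{g}(Z)^e$ has rank at most $rN'$.

If $\mathbf{g}$ is not nilpotent, then $r>0$.
\end{lemma}
\begin{proof}
Let $Y$ be the generic point of size $N$. By Amitsur's theorem \cite{Am}, its components lie in a skew field $\Delta$ of $N\times N$ matrices. So $\mathbf{g}(sY)$ is an $e\times e$ matrix over the skew field $\Delta((s))$. Its powers from the $e$th on all have the same rank $r_N\le e$ over $\Delta((s))$, and hence have rank $r_NN$ as ordinary matrices. Choose $N$ with $r:=r_N$ maximal, and let $Z_0$ be a general complex specialization of $Y$. This gives (i). Property (ii) holds because the relevant minors vanish identically. If $\mathbf{g}^e\ne0$, then $\mathbf{g}(sY)^e\ne0$ for large $N$.
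\end{proof}

\begin{lemma}\label{deep}
Suppose that $\r$ does not act nilpotently on $P'$. Then for all large $k$ there is a lattice $J_k\subseteq M_k$ such that $J_k/A$ has length at most $Ck$ and Loewy length at least $k/C$. There is also a $q\in V^k$ with $\ell(q)\le Ck$ and $\delta(q)\ge k/C$.
\end{lemma}
\begin{proof}
The matrix $\mu'(g)$ is not nilpotent, so $\mu'(g)(sZ_1)$ has a nonzero eigenvalue for some complex point $Z_1$. Its $i$th power therefore has order at most $Ci$ in $s$. Let $Z$ be the $k$-nilpotent point given by $sZ_1$ acting on columns over $\c[s]/(s^k)$. Then $g^i$ does not kill $\Psi'(Z)$ if $Ci<k$. Let $J_k/A$ be generated by the coordinates of $\Psi'(Z)$.

The nonzero entries of $G(Z)$ are entries of the matrices $\a_1^ju^{-1}$, $j<k$, where $\a_1:=\sum v_iZ_{1,i}$. So the bound on the length follows from Lemma~\ref{easy}(iii), and we may take for $q$ a suitable entry of some $\a_1^j$.
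\end{proof}

\begin{proposition}\label{gapprop}
If $\mu(\r)$ is nilpotent, then $R$ has quadratic growth. Otherwise $\gamma(n)\ge n^3/C$.
\end{proposition}
\begin{proof}
In the first case $H$ is finite-dimensional, so $\gamma(n)=O(n^2)$ by Proposition~\ref{upper}. The spaces $W_n$ give the lower bound.

In the second case Lemma~\ref{deep}, with $P'=T^d$, gives $q\in V^{Cn}$ with $\ell(q)\le Cn$ and $\delta(q)>4\kappa$. For large $n$, choose $y_1,\dots,y_l\in W_n$ with $l\ge n/C$ by applying Lemma~\ref{genpos} to the left lattice $A+Aq$. We claim that the map
$$
W_n^l\to V^{Cn},\qquad (x_\beta)\mapsto\textstyle\sum_\beta x_\beta q\,y_\beta
$$
is injective; this will prove the proposition.

Suppose the sum is zero, and let $\mathfrak{b}:=\{p\in A:pW_n\subseteq A\}$. For $p\in\mathfrak{b}$ we have $px_\beta q\in Aq$, so the choice of the $y_\beta$ gives $px_\beta q\in Q_{2\kappa}$. The left module $A/\mathfrak{b}$ has Loewy length at most $\kappa$, hence $\delta(x_\beta q)\le3\kappa$. If some $x_\beta\ne0$, Lemma~\ref{easy}(ii) gives $\delta(q)\le4\kappa$, a contradiction.
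\end{proof}

\section{Graded algebras of matrices}\label{graded}

This section is independent of the preceding ones. It proves the alternative for homogeneous matrices over the algebra $\cz$ of noncommutative polynomials.

We consider graded free right $\cz$-modules of finite rank, allowing the basis vectors to have rational degrees. Graded submodules of these are free (see \cite{C}). Hence the kernel of a homogeneous map between two of them is a direct summand, and the ranks of the kernel and the image add up to the rank of the source.

\begin{proposition}\label{gr}
Let $P$ be such a module, of rank $e$, and let $\Sigma$ be a finite-dimensional space of endomorphisms of $P$, all homogeneous of the same positive degree. Suppose that for no $n\ge1$ do two elements of $\Sigma^n$ generate a free algebra. Then $P$ has a flag of $\Sigma$-stable graded direct summands such that, on each quotient, every $\Sigma^n$ acts through a space of dimension at most $e^3$. Consequently:

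\textup{(i)} a subspace of $\Sigma$ of codimension at most $e^4$ is strictly upper triangular in some homogeneous basis;

\textup{(ii)} $\dim\Sigma^n$ is bounded by a polynomial in $n$.
\end{proposition}
\begin{proof}
Assertion (i) is clear from the flag. For (ii), expand a product of $n$ block triangular matrices: each term has fewer than $e$ off-diagonal factors, separated by products of diagonal blocks.

The hypothesis passes to subquotients. So it suffices to prove $\dim\Sigma^n\le e^3$ when $\Sigma\neq0$ and $P$ has no stable graded summands except $0$ and $P$. Let $\Gamma:=\bigoplus_{n\ge0}\Sigma^n$. Among the nonzero homogeneous $h\in\Gamma$ of positive degree, choose one with a homogeneous factorization
$$
h=\sigma\eta,\qquad P\xrightarrow{\eta}P_0\xrightarrow{\sigma}P,
$$
through a free module $P_0$ of the least possible rank $r\le e$. By minimality, $\sigma$ is injective and the image of $\eta$ lies in no proper graded summand of $P_0$.

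The space $\Gamma_0:=\eta\Gamma\sigma$ is closed under multiplication. If $x=\eta y\sigma$ is a nonzero homogeneous element of it, then $hyh=\sigma x\eta\ne0$. So $x$ does not factor through a free module of rank less than $r$; in particular, $x$ is injective.

Let $x_i=\eta y_i\sigma$ $(i=1,2)$ be nonzero, with $y_i\in\Sigma^n$. The elements $hy_1,hy_2$ satisfy a homogeneous relation. Since $hy_i\sigma=\sigma x_i$, so do $x_1,x_2$. As in Jategaonkar's argument \cite{J}, a relation of least degree has the form $x_1x_1'=x_2x_2'\ne0$. Hence $x_1P_0\cap x_2P_0$ contains the image of a nonzero homogeneous element of $\Gamma_0$.

Now let $x_1,\dots,x_k$ be a basis of $\eta\Sigma^n\sigma$, and $N_i:=x_1P_0+\dots+x_iP_0$. The intersection $N_i\cap x_{i+1}P_0$ is the kernel of the surjection $N_i\oplus x_{i+1}P_0\to N_{i+1}$. By the last two paragraphs it has rank at least $r$. By induction, $N_k$ has rank at most $r$. Evaluation at a basis vector of $P_0$ of least degree embeds $\eta\Sigma^n\sigma$ in the lowest degree part of $N_k$. Hence $\dim\eta\Sigma^n\sigma\le r$, for every $n$.

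Finally, the intersection of the kernels of the maps $\eta y$, for homogeneous $y\in\Gamma$, is a proper stable summand, hence zero. Since the rank must drop at each step, at most $e$ elements $y_i$ suffice to make it zero. Dually, there are at most $e$ homogeneous $y'_j\in\Gamma$ such that no nonzero map $P\to\cz$ vanishes on the images of all the $y'_j\sigma$. So $x\mapsto(\eta y_ixy'_j\sigma)_{i,j}$ is injective on $\Sigma^n$, and $\dim\Sigma^n\le e^2r$.
\end{proof}

\section{Algebras that contain no free algebra}\label{nofree}

From here to the end of Section~\ref{proof} we assume that $R$ contains no free algebra. The aim of this section is to describe $H$ under that assumption.

We first note that \emph{any two elements of $R$ satisfy a homogeneous relation} (cf.\ \cite{MM}). To see this, take a relation $f=\sum f_j$ with the fewest nonzero homogeneous parts, and suppose that it has two distinct parts $f_0,f_1$. For either of the two letters $y$, the relation $f_0yf-fyf_0$ has fewer parts, so $f_0yf_1=f_1yf_0$ as polynomials. As $f_0$ and $f_1$ have different degrees, comparison of leading words shows that this cannot hold for both letters.

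Fix a maximal flag of $H$-stable direct summands of $T^d$. Let $\mu_1:\Pi\to M_e(T)$ be the representation on one of its quotients, in some basis. Then $\mu_1(h)=\alpha\theta(h)\beta$ for fixed matrices $\alpha,\beta$ over $T$.

We say that a subspace $\Sigma\subset\r$ has \emph{slope at least $\rho$} if, for some basis and some rational weights $t_1,\dots,t_e$,
\begin{equation}\label{slope}
\ord\mu_1(h)_{ij}\ge\rho+t_j-t_i\qquad(h\in\Sigma).
\end{equation}
The terms of degree exactly $\rho+t_j-t_i$ then form a matrix $\bar h$, the \emph{leading form} of $h$. It is an endomorphism of degree $\rho$ of the graded free module $P$ with basis vectors $e_i$ of degree $t_i$. Let $\bar\Sigma$ be the space of these leading forms.

\begin{lemma}\label{transfer}
If $\Sigma$ is finite-dimensional and $\rho$ is a positive rational number, then $\bar\Sigma$ satisfies the hypothesis of Proposition~\ref{gr}.
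\end{lemma}
\begin{proof}
Suppose that $x_1,x_2\in\bar\Sigma^n$ generate a free algebra. Passing to powers, we may assume that their degree $\rho'$ is an integer. Their $(i,j)$ entries then vanish unless $t_j-t_i\in\mathbb{Z}$, so we may replace the weights by their integer parts. Choose an integer $c\ge\max t_i$. The submodule $P_{\ge c}$ is free on the elements $e_iw$ of degree $c$; let $D$ be its rank. On it $x_1,x_2$ act by matrices $\mathbf{x}_1,\mathbf{x}_2$, all of whose entries are homogeneous of degree $\rho'$, and these matrices still generate a free algebra.

Pair series with polynomials by declaring the words orthonormal. For $f\in\cz$ homogeneous of degree $k\rho'$, define
$$
f^\flat:=\sum_{s\in\{1,2\}^k}\langle\mathbf{x}_{s_1}\cdots\mathbf{x}_{s_k},f\rangle\,y_{s_1}\cdots y_{s_k}\ \in\ M_D(\c\langle y_1,y_2\rangle).
$$
The map $f\mapsto f^\flat$ is multiplicative. In degree $k\rho'$ its rank is the dimension of the span of all the entries of the $2^k$ independent products of the $\mathbf{x}_i$. This is at least $2^k/D^2$. By Proposition~\ref{gr}(ii), there are $f_1,f_2$ of the same degree such that $f_1^\flat,f_2^\flat$ generate a free algebra. Substituting $f_1,f_2$ in a homogeneous relation between $f_1(v)$ and $f_2(v)$, we get a homogeneous $f\in\cz$ with $f(v)=0$ and $f^\flat$ not nilpotent.

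On the other hand, every nonzero coefficient of an entry of $(f^k)^\flat$ has the form
$$
\langle\mu_1(h)_{ij}\,w,\ w'f^k\rangle,\qquad h\in\r^k,
$$
where $w,w'$ are words of bounded length. The series $\mu_1(h)_{ij}w$ is a convergent linear combination of terms $w_1\tau w_2$, where $w_1,w_2$ are words and $\tau$ is a homogeneous component of an entry of $\theta(h)$. For large $k$ all these $\tau$ have degree at least $|w'|+2\deg f$. In the pairing with $w'f^k$, the part $\tau$ therefore covers a whole factor $f$. So $\langle w_1\tau w_2,w'f^k\rangle$ is the pairing of $\tau$ with an element of the ideal generated by $f$. By \eqref{theta} this is zero, because $f(v)=0$. Thus $f^\flat$ is nilpotent, a contradiction.
\end{proof}

\begin{lemma}\label{quasi}
There are an integer $c$ and a finite-dimensional space $\mathcal{K}\subset\Pi$ containing $1$ such that, for any nonzero $x,y\in M_e(T)$, some $h\in\mathcal{K}$ satisfies
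$$
\ord(x\mu_1(h)y)\le\ord x+\ord y+c .
$$
\end{lemma}
\begin{proof}
Write a row of $x$ of least order as $\sum w\eta_w$, and a column of $y$ of least order as $\sum\sigma_{w'}w'$, where the words have lengths $\ord x$ and $\ord y$. This reduces us to the case of a row $\eta$ and a column $\sigma$ of order zero. Since $\mu_1(\Pi)$ is finite-dimensional modulo any fixed order, we need only find a $c$ such that $\eta\mu_1(\Pi)\sigma$ always contains a series of order at most $c$.

Suppose there is none. For infinitely many $c$ there is then a counterexample in which a fixed entry of $\eta$ and a fixed entry of $\sigma$ have constant term $1$. With this normalization, the condition $\eta\mu_1(\Pi)\sigma=0$ is a countable system of polynomial equations in the coefficients of $\eta$ and $\sigma$, and every finite subsystem is solvable. As $\c$ is uncountable and algebraically closed, the whole system is solvable. So for some $\eta$ the stable submodule
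$$
K:=\{\sigma\in T^e:\eta\mu_1(\Pi)\sigma=0\}
$$
is nonzero and proper.

Choose elements of $K$ whose constant terms form a basis of the space of constant terms of $K$, and extend them to a basis of $T^e$. If they do not generate $K$, then $K$ contains a nonzero $\sigma$ in the span of the other basis vectors. Write $\sigma=\sum\sigma_ww$ with $|w|=\ord\sigma$. All the $\sigma_w$ lie in $K$ and in that span, and one of them has a nonzero constant term, which is impossible. So $K$ is a direct summand, contradicting the maximality of the flag.
\end{proof}

\begin{proposition}\label{blocks}
Modulo matrices of order at least $n$, the algebra $\mu_1(\Pi)$ has dimension $O(n)$.
\end{proposition}
\begin{proof}
Let $n\ge1$, and let $\Sigma_0\subset\r$ be a finite-dimensional space such that $\ord\mu_1(h)=n$ for all nonzero $h\in\Sigma_0$. It is enough to bound $\dim\Sigma_0$ independently of $n$. The space $\Sigma_0\mathcal{K}$ has slope at least $n$.

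Suppose that $\Sigma\subseteq\Sigma_0$ and that $\Sigma\mathcal{K}$ has slope at least $\rho$, where $\rho>0$ and $e!\,\rho\in\mathbb{Z}$. By Lemma~\ref{transfer} and Proposition~\ref{gr}(i), there is a subspace $\Sigma'\subseteq\Sigma$ of codimension at most $e^4\dim\mathcal{K}$ such that the leading forms of $\Sigma'\mathcal{K}$ are strictly upper triangular in some homogeneous basis of $P$. Use this as a basis of $T^e$, with its degrees as weights. Then \eqref{slope} holds for $\Sigma'\mathcal{K}$, and is strict for $i\ge j$.

Let $o_{ij}\in\mathbb{Z}\cup\{\infty\}$ be the least order of the $(i,j)$ entries of $\mu_1(\Sigma'\mathcal{K})$. Every cycle of indices contains a step with $i\ge j$, so the mean of the $o_{ij}$ along it exceeds $\rho$. A simple cycle has length at most $e$, so its mean is at least $\rho':=\rho+1/e!$. Let $t'_j$ be the least sum of the numbers $o-\rho'$ along a path (possibly empty) ending at $j$. Then $o_{ij}\ge\rho'+t'_j-t'_i$. Thus $\Sigma'\mathcal{K}$ has slope at least $\rho'$.

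After $(c+1)\,e!$ such steps we reach a subspace $\Sigma\subseteq\Sigma_0$, of codimension bounded independently of $n$, such that $\Sigma\mathcal{K}$ has slope at least $n+c+1$. Products of $k$ elements of $\mu_1(\Sigma\mathcal{K})$ then have order at least $k(n+c+1)-O(1)$ as $k\to\infty$. But if $0\ne x\in\Sigma$, Lemma~\ref{quasi} gives products $\mu_1(xh_1xh_2\cdots x)$ of $k$ such elements with order at most $k(n+c)$. Hence $\Sigma=0$.
\end{proof}

We now assemble the blocks. Let $O:=\c[[g]]\subseteq\Pi$.

\begin{proposition}\label{span}
There are finitely many products $Oh_1Oh_2\cdots Oh_k$, with $h_i\in\Pi$, whose images span a dense subspace of $H$.
\end{proposition}
\begin{proof}
Take a composition series of $\F^d$ refining our flag, and choose bases of its factors. Let $\mathcal{N}$ be the ideal of $\Pi$ annihilating all the factors; then $\mu(\mathcal{N})^d=0$. Give $\Pi/\mathcal{N}$ the order function coming from its matrices on the factors. These matrices are obtained from the diagonal blocks $\mu_1$ by multiplying by fixed matrices over $\F$.

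Let $\bar\r$ be the image of $\r$ in $\Pi/\mathcal{N}$, and $\bar\r_n$ its subspace of elements of order at least $n$. By Proposition~\ref{blocks}, $\bar p(n):=\dim\bar\r/\bar\r_n$ is $O(n)$. By Lemma~\ref{g}, $\ord(gh)\le\ord h+C$ for $h\in\bar\r$. Hence
$$
\dim\bar\r/(g\bar\r+\bar\r_n)\le\bar p(n)-\bar p(n-C).
$$
The left side is nondecreasing, and the right side is bounded for infinitely many $n$. Also $g\bar\r$ is closed, being a continuous image of the linearly compact space $\r$. So $g\bar\r$ has finite codimension. By iteration, $\Pi=\mathcal{G}+\mathcal{N}$, where $\mathcal{G}=\sum Oh_i$ is a finite sum containing $1$.

Let $\Pi_0$ be a dense subalgebra of $\Pi$ with finitely many generators $x_j$. Write $h_ix_j\in\mathcal{G}+n_{ij}$ with $n_{ij}\in\mathcal{N}$. Induction on the length of a word in the $x_j$ gives
$$
\Pi_0\subseteq\mathcal{G}+\textstyle\sum On_{ij}\Pi_0 .
$$
Substitute this inclusion into itself $d$ times, and use $\mu(\mathcal{N})^d=0$.
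\end{proof}

For $h\in\Pi$ and $f=\sum f_{kk'}\X^k\Y^{k'}\in\c[[\X,\Y]]$, put $f\cdot h:=\sum f_{kk'}\,g^khg^{k'}$.

\begin{corollary}\label{torsion}
Suppose that for every $h\in\Pi$ there is an $f\ne0$ with $\mu(f\cdot h)=0$. Then $p(n)=O(n)$.
\end{corollary}
\begin{proof}
Let $\X^i\Y^j$ be the first monomial of $f$, ordering by degree and then lexicographically. Modulo any given order, the relation $\mu(f\cdot h)=0$ shows that $\mu(OhO)$ is spanned by the $\mu(g^khg^{k'})$ with $k<i$ or $k'<j$. So $OhO$ may be replaced by a fixed finite sum of spaces $h'Oh''$. By induction the same is true of each product in Proposition~\ref{span}. Modulo order $n$, the image of $h'Oh''$ has dimension at most $n$.
\end{proof}

\section{An inequality of Hodge index type}\label{index}

So far we know only that $R$ has polynomial growth. The next proposition is the key to the exponent $3$. It imitates the following argument on a projective surface: if a curve has small intersection number with a divisor, then few conditions force a section to vanish to high order along the curve, and so there cannot be many sections.

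\begin{proposition}\label{hodge}
Suppose that $\mu(\r)$ is not nilpotent. There are constants $\epsilon,C>0$ such that, for all large $n$, any subspace $E\subseteq V^n$ whose nonzero elements satisfy $\zeta(r)<\epsilon n^2$ has dimension at most $Cn^3$.
\end{proposition}
\begin{proof}
Let $P'$ be the first member of our flag on which $\r$ does not act nilpotently. Then $\mu'$ is triangular with two diagonal blocks: the first has finite-dimensional image, and the second is as in Proposition~\ref{blocks}. The off-diagonal block of a word in the generators of $\Pi$ is a sum of products of three terms: an element of the first block, the off-diagonal block of a generator, and an element of the second block. So $\mu'(\Pi)$ has dimension $O(n)$ modulo order $n$.

An element $h$ with $\ord\mu'(h)\ge n$ kills $M_n/A$. The socle of $M_n/A\subseteq L_n/A$ has length $O(n)$, by Proposition~\ref{facts}(d). As in Proposition~\ref{upper}, we obtain
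\begin{equation}\label{thin}
|M_n/A|=O(n^2).
\end{equation}

Let $k$ be a fixed multiple of $n$, so large that the module $J_k/A$ of Lemma~\ref{deep} has Loewy length at least $4\kappa+n$. Apply Lemma~\ref{genpos} to $J_k$ to get $x_1,\dots,x_l\in W_n$ with $l\ge\epsilon n$; this defines $\epsilon$. Put $M:=M_{k+c_1n}$ and $M':=M_{k+(c_1+1)n}$. By Lemma~\ref{Mn} and \eqref{kappa},
$$
\textstyle\sum x_\alpha J_k\subseteq M+Q_\kappa,\qquad V^nM\subseteq M'+Q_\kappa .
$$
By the choice of the $x_\alpha$, the image of $\sum x_\alpha J_k$ in $Q/Q_\kappa$ maps onto $\bigl(J_k/(J_k\cap Q_{2\kappa})\bigr)^l$. So this module is a subquotient of $M/A$, and each of its $l$ summands has Loewy length at least $2\kappa+n$. Therefore any submodule of $M/A$ with quotient of Loewy length at most $2\kappa$ has length at least $ln\ge\epsilon n^2$. By Lemma~\ref{easy}(ii), no nonzero $r\in E$ maps $M$ into $Q_{2\kappa}$.

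By \eqref{thin}, there is a $j$ with $\kappa\le j<2\kappa$ such that $(M'\cap Q_{j+1})/(M'\cap Q_j)$ has length $O(n)$. This is the socle of $(M'+Q_j)/Q_j$. We have just seen that left multiplication embeds $E$ in
$$
\Hom_A\bigl(M/A,\ (M'+Q_j)/Q_j\bigr).
$$
The dimension of this space is at most $|M/A|$ times the length of that socle, which is $O(n^3)$.
\end{proof}

\section{Proof of Theorem~\ref{T1}}\label{proof}

The four cases exclude each other, since commutative subalgebras have at most linear growth. By Propositions~\ref{upper} and \ref{gapprop}, it remains to show that $p(n)=O(n)$ when $R$ is noncommutative, contains no free algebra, and $\mu(\r)$ is not nilpotent. Suppose this is false. By Corollary~\ref{torsion}, there is an $h_0\in\Pi$ with $\mu(f\cdot h_0)\ne0$ for all $f\ne0$. We shall use $h_0$ to construct a space contradicting Proposition~\ref{hodge}.

\subsection{Two independent eigenvalues}
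Apply Lemma~\ref{rank} to $\mu(g)$ to get $r>0$, $N$ and $Z_0$. Let $\chi_s\in\c[[s]][\X]$ be the monic polynomial of degree $rN$ whose roots are the nonzero eigenvalues of $\mu(g)(sZ_0)$. These roots are Puiseux series of positive order. The ring
$$
\c[[s,\X,\Y]]/(\chi_s(\X),\chi_s(\Y))
$$
has dimension $1$, and it is finite over $\c[[\X,\Y]]$ because $\chi_s(0)\ne0$. So some nonzero $f_0\in\c[[\X,\Y]]$ lies in the ideal $(\chi_s(\X),\chi_s(\Y))$. Set
$$
h_1:=(\X^d\Y^df_0)\cdot h_0 .
$$
Then $\mu(h_1)\ne0$.

For a word $w=z_{i_1}\cdots z_{i_t}$, let $Z_w$ be the block bidiagonal point with diagonal blocks $s_0Z_0,\dots,s_tZ_0$, whose $i$th component has the identity in position $(j-1,j)$ if $i=i_j$, and zero there otherwise. Series can be evaluated at $Z_w$, giving matrices over $\c[[s_0,\dots,s_t]]$. Let $\mathbf{g}$ and $\mathbf{h}$ be the values of $\mu(g)$ and $\mu(h_1)$.

The matrix $\mathbf{g}$ has $rN(t+1)$ nonzero eigenvalues, namely the roots of the pairwise coprime polynomials $\chi_{s_i}$. Multiplying the off-diagonal blocks of $Z_w$ by a new variable gives a conjugate point, to which Lemma~\ref{rank}(ii) applies. So $\mathbf{g}^d$ has rank at most $rN(t+1)$. It follows that $\mathbf{g}^d=\sum_i\mathbf{g}^d\pi_i$, where $\pi_i$ is the spectral projection belonging to the roots of $\chi_{s_i}$, and that $\chi_{s_i}(\mathbf{g})\pi_i=0$. By the choice of $f_0$,
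\begin{equation}\label{offdiag}
\mathbf{h}=\sum_{i\ne j}\pi_i\mathbf{h}\pi_j .
\end{equation}
For the empty word this says that
\begin{equation}\label{kills}
\mu(h_1)(sZ_0)=0 .
\end{equation}

Now fix a word $w$ occurring in $\mu(h_1)$. Then $\mathbf{h}\ne0$, as we see by setting all the $s_i$ equal to zero and looking at the corner block. By \eqref{offdiag}, $\pi_i\mathbf{h}\pi_j\ne0$ for some $i\ne j$. Put $s_i=\sigma^\nu$ and $s_j=\tau^\nu$, with $\nu$ chosen so that $\chi_{s_i}$ and $\chi_{s_j}$ split. Multiply $\mathbf{h}$ on the left by $\prod_{k\ne i}\chi_{s_k}(\mathbf{g})$ and on the right by $\prod_{k\ne j}\chi_{s_k}(\mathbf{g})$, and then on each side by suitable linear factors of $\chi_{s_i}(\mathbf{g})$ and $\chi_{s_j}(\mathbf{g})$. We get a matrix of power series $\Theta\ne0$ with
$$
\mathbf{g}\Theta=\lambda(\sigma)\Theta,\qquad\Theta\mathbf{g}=\lambda'(\tau)\Theta,
$$
where $\lambda,\lambda'$ are nonzero series without constant term. Choose $n_0$ so that $\Theta$ is nonzero modulo the $s_k^{n_0}$, $k\ne i,j$. Let $\mathfrak{a}_n$ be the ideal generated by these powers together with $s_i^n$ and $s_j^n$.

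There is an $\epsilon_1>0$ such that, for large $n$,
\begin{equation}\label{indep}
\mu(f\cdot h_1)(Z_w)\not\equiv0\pmod{\mathfrak{a}_n}
\end{equation}
for every nonzero polynomial $f$ of degree at most $\epsilon_1n$ in each variable. For otherwise $f(\lambda,\lambda')\Theta\equiv0$, so that $f(\lambda,\lambda')$ has order at least $n-C$ in $\sigma,\tau$. But the products $\lambda^k\lambda'^{k'}$ have distinct lowest monomials, so this order is at most $C\epsilon_1n$.

\subsection{A space of dimension $n^2$}
Let $\a:=\sum v_kZ_{0,k}$. The diagonal and upper blocks of $(1-\sum v_kZ_{w,k})^{-1}$ are products of consecutive matrices $(1-s_k\a)^{-1}$, separated by generators. Hence its coefficients modulo $\mathfrak{a}_n$ lie in the product space $E_nE_n$, where
$$
E_n:=V^{n_1}\cdot\operatorname{span}\{\text{entries of }\a^k:k<n\}\cdot V^{n_1}
$$
and $n_1$ is a fixed integer. By Lemma~\ref{easy}(iii), the lattices $J:=E_nA$ and $J':=AE_n$ have length $O(n)$ over $A$.

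Let $n'=\lfloor\epsilon_2n\rfloor$, where $\epsilon_2>0$ is a small constant. Put $\kappa':=\kappa(n')$, $J_1:=J\cap Q_{2\kappa'}$ and $J_1':=J'\cap Q_{2\kappa'}$. Consider the elements
$$
h=g^kh_1g^{k'},\qquad\epsilon_1n/2\le k,k'\le\epsilon_1n .
$$
We claim that the functionals $\varphi^h$ of \eqref{theta} vanish on $J_1J'+JJ_1'$.

If $q$ lies in this space, then $qu^{-1}$ is a sum of products $x(eu^{-1})y$, where $e$ is an entry of a power of $\a$, and $x,y\in\B$ satisfy $\delta(x),\delta(y)\le2\kappa'+C$. If $\epsilon_2$ is small and $n$ is large, then $g^k$ kills $P(x)$ and $g^{k'}$ kills $P(y)$. By \eqref{kills} and Proposition~\ref{mu}, $h_1$ kills $P(eu^{-1})$. So $h$ kills $P(qu^{-1})$, by \eqref{prod}. This proves the claim.

By \eqref{indep}, the matrices $\theta(h)(Z_w)=\mu(h)(Z_w)\,\theta(1)(Z_w)$ are linearly independent modulo $\mathfrak{a}_n$. They are determined modulo $\mathfrak{a}_n$ by the restrictions to $E_nE_n$ of the $d^2$ functionals $\varphi^h$. As $h$ varies, these restrictions therefore span a space of dimension at least $n^2/C$. Hence there is a subspace $E^0\subseteq E_nE_n\subseteq JJ'$ with
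\begin{equation}\label{E0}
\dim E^0\ge n^2/C,\qquad E^0\cap(J_1J'+JJ_1')=0 .
\end{equation}

\subsection{A space of dimension $n^4$}
Apply Lemma~\ref{genpos}, with $n'$ in place of $n$, to $J$ and to $J'$. We get $x_1,\dots,x_l$ and $y_1,\dots,y_l$ in $W_{n'}$, with $n/C\le l\le n$, and well-defined homomorphisms
$$
\tilde J:=\textstyle\sum x_\alpha J\to(J/J_1)^l,\qquad\tilde J':=\sum J'y_\beta\to(J'/J_1')^l,
$$
sending $\sum x_\alpha q_\alpha$ to $(q_\alpha)$ and $\sum q'_\beta y_\beta$ to $(q'_\beta)$. Torsion-free modules over $A$ are flat, so $\tilde J\otimes_A\tilde J'=\tilde J\tilde J'$ and $J\otimes_AJ'=JJ'$. The tensor product of the two homomorphisms is thus a linear map
$$
\tilde J\tilde J'\to\bigl(JJ'/(J_1J'+JJ_1')\bigr)^{l^2},\qquad\textstyle\sum x_\alpha q_{\alpha\beta}y_\beta\mapsto(q_{\alpha\beta}).
$$
By \eqref{E0}, the sum $E:=\sum_{\alpha,\beta}x_\alpha E^0y_\beta$ is direct. So $E\subseteq V^{Cn}$ and $\dim E\ge n^4/C$.

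However, $(\tilde J+A)/A$ has length at most $l(\kappa'+|J/A|)=O(n^2)$, and the same is true for $\tilde J'$. By Lemma~\ref{easy}(i) and \eqref{zeros}, we have $\zeta(r)\le Cn^2$ for all nonzero $r\in E$. Proposition~\ref{hodge}, applied with a large fixed multiple of $n$, now gives $\dim E=O(n^3)$. This contradiction proves the theorem. \qed

\begin{remark}
The proof gives a criterion for case (2). By Propositions~\ref{mu} and \ref{gapprop}, a noncommutative $R$ has quadratic growth if and only if the Loewy lengths $\delta(r)$, $r\in R$, are bounded.
\end{remark}

\section{Some properties of $\D(U)$}\label{app}

Here we supply the proof of Proposition~\ref{facts}. The formal adjoint is an anti-automorphism of $A$, so it is enough to argue on one side. By a \emph{puncture} we mean a point of the smooth completion of $U$ that does not lie in $U$.

\begin{proof}[Proof of \textup{(a)} and \textup{(b)}]
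Since $u$ is monic, the modules in $S$ and their duals are finitely generated over $\O(U)$. They are therefore nonzero vector bundles with connection. The groups $\Hom$ and $\Ext^1$ between them are de Rham cohomology groups of connections on a curve, so they are finite-dimensional. This gives (a).

Let $\rk N$ be the dimension over $\K$ of $N\otimes_A\Lambda$, where $\Lambda:=\K[\d]$. For $r\ne0$, write $\Lambda\cap r^{-1}\Lambda=r_1\Lambda$ and $r_2:=rr_1$. The localizations of $P(r)$ and $P(r^{-1})$ are $\Lambda/r_1\Lambda$ and $\Lambda/r_2\Lambda$. Hence $\rk P(r^{-1})-\rk P(r)$ is the order of $r$ in $\d$. On $V^n$ this is at most $Cn$.
\end{proof}

\begin{proof}[Proof of \textup{(c)}]
Let $x$ be a local parameter at a puncture, with valuation $\operatorname{val}$. The function $\sum f_i\d_x^i\mapsto\max(2i-\operatorname{val}f_i)$ is the negative of a valuation on $\K[\d]$. It extends to $Q$, and is at most $Cn$ on $V^n$. So an operator in $V^n\cap A$ has order $O(n)$, and its leading coefficient has poles of order $O(n)$ at the punctures. For each order these coefficients form a space of dimension $O(n)$.
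\end{proof}

\begin{proof}[Proof of \textup{(d)}]
Let $F\in S$, $N:=F^\vee$ and $L:=V_1^nA$. Since $L$ is projective, $\Ext^1_A(F,L)=L\otimes_AN$. So $\Hom_A(F,L/A)$ is the kernel of the natural map $N\to L\otimes_AN$. It suffices to show that the sections in this kernel have poles of order $O(n)$ at each puncture.

Trivialize the completion of $N$ at a puncture as $\c((x))^e$. Introduce an indeterminate $\lambda$, and let $A$ act, through the connection, on
$$
\tilde N:=x^\lambda\,\c(\lambda)((x))^e .
$$
Let $\mathfrak{o}$ be the local ring of $\c[\lambda]$ at $\lambda=0$. For $k\ge0$, let $\tilde N_k$ consist of the series whose coefficient of $x^{\lambda+j}$ lies in $\mathfrak{o}^e$ for all $j<-k$. We call a linear map of $\tilde N$ \emph{bounded} if, for some $c$, it sends every $\tilde N_k$ into $\tilde N_{k+c}$.

Each nonzero element of $A$ acts bijectively on $\tilde N$, and both it and its inverse are bounded. To see this, note that it acts as a matrix over $\c((x))[\d]$ with invertible leading coefficient. By the Euclidean algorithm, this matrix is a product of elementary matrices and nonsingular diagonal ones. So we may consider a single nonzero scalar operator. It has the form
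$$
x^{\lambda+j}\mapsto\sum_{i\ge i_0}p_i(\lambda+j)\,x^{\lambda+j+i},
$$
where the $p_i$ are polynomials and $p_{i_0}\ne0$. This is triangular, and its diagonal entries $p_{i_0}(\lambda+j)$ are nonzero, and are units of $\mathfrak{o}$ for $j\ll0$. The assertion follows.

Thus $Q$ acts on $\tilde N$ by bounded maps. The space $N':=x^\lambda\mathfrak{o}((x))^e$ is an $A$-submodule, with $N'/\lambda N'=\c((x))^e$, and $LN'\subseteq\tilde N_{cn}$ for a fixed $c$. Discarding the terms with $j\ge-cn$ and setting $\lambda=0$, we get a map
$$
L\otimes_A\c((x))^e\to\c((x))^e/x^{-cn}\c[[x]]^e
$$
which sends $1\otimes\phi$ to the class of $\phi$. So if $1\otimes\phi=0$, then $\phi$ has a pole of order at most $cn$.
\end{proof}

\begin{proof}[Proof of \textup{(e)}]
Filter $Q$ by the order in $\d$, so that $\gr R\subseteq\K[\xi^{\pm1}]$. If two elements $a,b\in R$ have algebraically independent symbols, then the $a^ib^j$ are linearly independent. Otherwise $\gr R$ has transcendence degree at most $1$; we show that $R$ is then commutative.

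Let $a\in R\setminus\c$. After subtracting a constant, we may assume that its symbol $\bar a$ is transcendental over $\c$. If $a$ is not central, let $t$ be the largest amount by which $[a,\,\cdot\,]$ raises the order on $R$. Then $[a,\,\cdot\,]$ induces a nonzero derivation of $\gr R$, of degree $t$, annihilating $\bar a$. This is impossible, since $\gr R$ is a domain of characteristic zero which is algebraic over $\c[\bar a]$.
\end{proof}

\section{Proof of Theorem~\ref{T2}}

Let $A$ now be the quantum torus generated by $x^{\pm1},y^{\pm1}$ with $yx=qxy$. It is a hereditary Noetherian domain, and its finitely generated torsion modules have finite length (see \cite{MP}). Apart from these properties, Sections~\ref{poles}--\ref{proof} used only Proposition~\ref{facts}, so it is enough to verify that proposition for $A$.

Write $v_i=u^{-1}b_i$ with $u,b_i\in A$ and $u$ not a unit. After a monomial change of generators, we may assume that the monomials of $u$ have distinct degrees in $y$. The extreme coefficients of $u$, as a Laurent polynomial in $y$, are then units. So the modules in $S$ and their duals are finitely generated over $\c[x^{\pm1}]$. They are free, because a finite subset of $\c^*$ stable under multiplication by $q$ is empty. The anti-automorphism fixing $x$ and inverting $y$ takes the place of the formal adjoint.

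(a) Let $N$ be dual to a module in $S$, and $0\ne a\in A$. The kernel of $a$ on $N$ consists of rational solutions of a linear $q$-difference system, so it is finite-dimensional. Since $a$ raises the orders of the poles at $0$ and $\infty$ by a bounded amount, the cokernel is finite-dimensional too. Thus $\Hom$ and $\Ext^1$ from $A/Aa$ to $N$ are finite-dimensional. Every simple left module is a quotient of some $A/Aa$, and (a) follows from the long exact sequence.

(b) Use the rank over $\c(x)$, with $\c(x)[y^{\pm1}]$ in place of $\Lambda$. The order in $\d$ is replaced by the sum of the degrees in $y$ and in $y^{-1}$.

(c) The degrees in $x^{\pm1}$ and $y^{\pm1}$ extend to $Q$, and are at most $Cn$ on $V^n$. So the exponents occurring in $V^n\cap A$ lie in a square of side $O(n)$.

(d) Repeat the proof in Section~\ref{app} at the two punctures $x=0,\infty$. The twist by $x^\lambda$ now means multiplying the action of $y$ by an indeterminate $t$, and $\mathfrak{o}$ is the local ring at $t=1$. At $x=0$, say, the ring $\c((x))[y^{\pm1}]$ is Euclidean, and the diagonal entries of a scalar operator are $p_{i_0}(tq^j)$ for a nonzero Laurent polynomial $p_{i_0}$. They are units for $|j|\gg0$, because $q$ is not a root of unity.

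(e) Filter $Q$ by the lexicographically leading exponent in $\mathbb{Z}^2$. If two elements of $R$ have linearly independent leading exponents, take them for $a$ and $b$. Otherwise all the leading exponents lie in a cyclic group. Then $\gr R$ is commutative of transcendence degree at most $1$, and the argument of Section~\ref{app} shows that $R$ is commutative. \qed

\end{document}
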